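\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Ql}{\overline{\Q}_{\ell}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Frac}{\mathrm{Frac}\,}
\newcommand{\Hom}{\mathrm{Hom}}
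\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\lam}{\lambda}
\newcommand{\vp}{\varphi}

\begin{document}

\title[Crystalline companions without Frobenius]
{Crystalline companions of local systems without Frobenius structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every semisimple $\ell$-adic local system ($\ell\neq 2,p$) on a
projective smooth variety over $\overline{\F}_p$ has a crystalline companion:
an isocrystal which has the same Betti numbers after any Schur functor and any
pull-back to a proper smooth variety. The local system need not descend to a
finite field, and the variety need not lift to characteristic zero. Any finite
number of these equalities can be realized by an overconvergent
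$F$-isocrystal, and this holds also on open varieties.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $k$ be an algebraic closure of $\F_p$ and let $X$ be a connected smooth
variety over $k$. The theory of $p$-adic cohomology is guided by the principle
that isocrystals on $X$ play, for the prime $p$, the role which $\ell$-adic
local systems play for $\ell\neq p$. This principle makes two predictions. The
first is that both kinds of coefficients are stable under the same operations.
Berthelot's conjecture \cite{Be2} and Shiho's theorem on the generic
overconvergence of relative rigid cohomology \cite{Sh} are of this kind. The
second is that there are enough isocrystals: each local system should have a
$p$-adic counterpart with the same cohomological behaviour.

For arithmetic local systems, that is, those which descend to a model of $X$
over a finite field, the second prediction is Deligne's conjecture on
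crystalline companions \cite[1.2.10]{D1}. It was proved by Abe \cite{A} for
curves and by Kedlaya \cite{Ke3} in general. Here the counterpart is
characterized by its Frobenius traces. But local systems on $X$ come in
uncountable families, and most of them have no Frobenius traces. The purpose of
this paper is to construct counterparts for all semisimple local systems. We
characterize them by Betti numbers. For a tuple $\cF=(\cF_1,\dots,\cF_m)$ and a
tuple of partitions $\lam=(\lam_1,\dots,\lam_m)$, we put
$S_{\lam}\cF:=\bigotimes_i S_{\lam_i}\cF_i$, where $S_{\lam_i}$ is the Schur
functor.

\begin{defn}\label{defcomp}
Let $\cF=(\cF_1,\dots,\cF_m)$ be local systems on $X$. A tuple of isocrystals
$E=(E_1,\dots,E_m)$ on $X$ is called a crystalline companion of $\cF$ if
\begin{equation}\label{betti}
\dim H^q(Y,g^*S_{\lam}\cF)=\dim H^q_{\crys}(Y,g^*S_{\lam}E)
\end{equation}
holds for every morphism $g:Y\lra X$ from a proper smooth variety, every $\lam$
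and every $q$.
\end{defn}

Thus a companion has the same ranks as $\cF$, the same numbers of invariant
tensors on each such $Y$, and Gauss--Manin systems of the same ranks in each
proper smooth family over which it is pulled back. Our main result is the
following.

\begin{thm}\label{main}
Let $X$ be a connected projective smooth variety over $k$ and let
$\ell\neq 2,p$. Then every finite tuple of irreducible $\ell$-adic local
systems on $X$ has a crystalline companion consisting of irreducible
isocrystals.
\end{thm}

By taking direct sums, every semisimple local system has a semisimple
companion. If only finitely many of the equalities \eqref{betti} are required,
we can do more: the isocrystals can be chosen to be overconvergent
$F$-isocrystals, and $X$ need not be proper.

\begin{thm}\label{main2}
Let $X$ be a connected smooth variety over $k$, let $\ell\neq 2,p$, let
$\cF=(\cF_1,\dots,\cF_m)$ be irreducible $\ell$-adic local systems on $X$, and
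let $G$ be the monodromy group of $\bigoplus_i\cF_i$. Fix finitely many triples
$(g,f,\lam)$, where $g:Y\lra X$ is a morphism and $f:Y\lra Z$ is a smooth
morphism to an integral variety. Then there exist overconvergent
$F$-isocrystals $E_1,\dots,E_m$, pure of weight $0$, on a model of $X$ over a
finite field, with the following properties.
\begin{enumerate}
\item The isocrystal underlying $E_i$ is irreducible, of the same rank as
$\cF_i$. The identity component of the monodromy group of the isocrystal
$\bigoplus_iE_i$ has the same root datum as $[G^{\circ},G^{\circ}]$.
\item For each triple there is a dense open $U\subseteq Z$ such that, for all
$z\in U(k)$, the equality
$$\dim H^q_{\rig}(Y_z,g^*S_{\lam}E)=
\text{the generic rank of }R^qf_*g^*S_{\lam}\cF$$
holds for $q=0$ and for the alternating sum over $q$. It holds for every $q$ if
$f$ is proper or of relative dimension at most one.
\end{enumerate}
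\end{thm}

For general $z$, the left hand side in (2) is the rank of the relative rigid
cohomology studied in \cite{Sh}. As a consequence of Theorem \ref{main2}, the
list of semisimple groups which occur as connected monodromy groups on $X$ is
the same for all odd $\ell\neq p$ and for $F$-isocrystals over finite fields
(Corollary \ref{groups}).

\begin{rem}
Let us state what is not proved. The companion in Theorem \ref{main} is not
claimed to be unique or convergent. We do not construct a local system from an
arbitrary isocrystal. We do not compare individual Betti numbers of open
varieties of dimension at least two; this is open even for constant
coefficients. The assumption $\ell\neq 2$ comes only from \cite{G}.
\end{rem}

We mention the closest earlier work. De Jong \cite{dJ} and Drinfeld \cite{Dr1}
produced arithmetic local systems as fixed points of Frobenius on smooth
deformation spaces, and de Jong--Esnault \cite{dJE} combined this with
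$\ell$-adic companions. Esnault--Groechenig \cite{EG} attached
$F$-isocrystals to rigid complex local systems. Esnault and Kerz \cite{EK2}
conjectured that arithmetic local systems are Zariski dense in every
Frobenius-stable closed subset of a deformation space. They proved this in rank
one \cite{EK1}, and they proposed to use it to transfer cohomological statements
from arithmetic to arbitrary semisimple local systems. We follow this proposal
in the first half of the paper, and so we have to prove their conjecture for
odd $\ell$ on the way (Corollary \ref{dense}).

The paper is organized as follows. In Section 1, we prove a fixed point theorem
for automorphisms of possibly singular complete local rings. In Section 2, we
use it to approximate a given local system by arithmetic ones, keeping any
finite set of Betti numbers unchanged. In Section 3, we pass to their
crystalline companions and prove Theorem \ref{main2}. This gives a sequence of
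$F$-isocrystals, over growing fields, which satisfy more and more of the
equalities \eqref{betti}. The sequence need not converge, and a $p$-adic limit
could have larger Betti numbers. In Section 4, we show instead that most of its
members lie in one Noetherian family of crystals, and that a very general point
of their Zariski closure has all the limiting Betti numbers. In Section 5, we
deduce Theorem \ref{main}.

\section*{Convention}

\noindent (1) We put $k=\overline{\F}_p$ and $W=W(k)$, and $\ell$ is a prime
different from $2$ and $p$. A variety is a separated scheme of finite type over
$k$. A model is a model over a finite subfield of $k$.

\noindent (2) A local system is a lisse $\Ql$-sheaf. An irreducible local
system on a connected smooth variety is called arithmetic if it comes from a
lisse sheaf with determinant of finite order on a model. By
\cite[1.3.4, 1.3.14]{D1}, this holds if and only if its isomorphism class is
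fixed by a power of Frobenius. The sheaf on the model is then pure of weight
$0$, with algebraic Frobenius eigenvalues (\cite{L}, \cite{D3}).

\noindent (3) Let $X$ be smooth and let $O$ be the ring of integers of a finite
extension of $W[1/p]$. An $O$-crystal is a coherent crystal on $X/W$ with a
$W$-linear action of $O$. On a local smooth formal lift of $X$ over $O$, it is
a coherent module with a topologically quasi-nilpotent integrable connection.
An isocrystal is an $O$-crystal up to isogeny, and we enlarge $O$ freely.
Dimensions are taken over $O[1/p]$, and irreducible means absolutely
irreducible. On a proper smooth variety, a convergent isocrystal gives an
isocrystal in this sense, with the same subobjects and the same cohomology
(\cite{O}). Overconvergent $F$-isocrystals on models have coefficients in
$\overline{\Q}_p$, as in \cite{A}.

\section{A fixed point theorem}

In this section, $\Lambda$ is the ring of integers of a finite extension of
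$\Q_{\ell}$, with uniformizer $\varpi$. Let $A$ be a complete Noetherian local
$\Lambda$-algebra with the same residue field as $\Lambda$. For a
$\Lambda$-automorphism $\vp$ of $A$, we put
$$A_{\vp}:=A/(\vp(a)-a \mid a\in A).$$
A point of $\Spec A[1/\ell]$ is called periodic if it lies in
$\Spec A_{\vp^n}$ for some $n\geq 1$.

\begin{thm}\label{fix}
Assume that $A$ is a domain of characteristic $0$ and that, for all $n\geq 1$,
the $\Lambda$-module $A_{\vp^n}$ is finitely generated and the ring
$A_{\vp^n}[1/\ell]$ is reduced. Then the periodic points are Zariski dense in
$\Spec A$.
\end{thm}

When $A$ is a power series ring, the existence of a periodic point follows from
Krull's principal ideal theorem, as in \cite{dJ}. The general statement was
suggested by the generalized principal ideal theorem of Eisenbud--Evans and
Bruns \cite{Br}.

\begin{proof}
Write $A=P/I$ with $P=\Lambda[[x_1,\dots,x_e]]$, and let $\fm$ be the maximal
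ideal of $P$. The scheme $\Spec A[1/\ell]$ has a regular closed point. By the
Jacobian criterion at this point, there exist $g_1,\dots,g_c\in I$ and
$s\in P\setminus I$ such that $sI\subseteq (g_1,\dots,g_c)$ and such that some
$c\times c$ minor $\Delta$ of $(\partial g_j/\partial x_i)$ is not in $I$. Let
$h\in P$ vanish at all periodic points. We have to show $h\in I$. Since $I$ is
prime and closed, it suffices to prove
\begin{equation}\label{goal}
hs^{c+1}\Delta\in I+\fm^N \qquad\text{for all } N\geq 1.
\end{equation}

Fix $N$. As $A/\fm^NA$ is finite, some power $\vp^n$ acts trivially on it.
Choose lifts $f_i\in\fm^N$ of $\vp^n(x_i)-x_i\in A$. Then
$P/(I,f_1,\dots,f_e)=A_{\vp^n}$. We may change each $f_i$ by an element of
$I\cap\fm^N$. By prime avoidance (\cite[Exercise 16.8]{M}), we can arrange
successively that $f_i$ lies in none of those minimal primes of
$(\varpi,f_1,\dots,f_{i-1})$ which do not contain $I$. Then a prime containing
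$(\varpi,f_1,\dots,f_i)$ but not $I$ has height at least $i+1$. For $i=e$ there
is no such prime, since $\dim P=e+1$. As $A_{\vp^n}/\varpi$ is Artinian,
$(\varpi,f_1,\dots,f_e)$ is a system of parameters of $P$, hence a regular
sequence. So $S:=P/(f_1,\dots,f_e)$ is flat over $\Lambda$, and the Koszul
complex $K(f)$ is a resolution of $S$.

The endomorphism $\psi$ of $P$ given by $x_i\mapsto x_i+f_i$ lifts $\vp^n$, so
$\psi(I)\subseteq I$. Hence we can write
$$\psi(g_j)-g_j=\sum_i b_{ji}f_i,\qquad
s(\psi(g_j)-g_j)=\sum_a v_{ja}g_a,$$
with $b_{ji}\equiv \partial g_j/\partial x_i$ modulo $(f_1,\dots,f_e)$.
Consider the Koszul algebra $K(g,f)$, with generators $\gamma_a,\epsilon_i$ of
degree one, $d\gamma_a=g_a$ and $d\epsilon_i=f_i$. The elements
$$w_j:=\sum_a v_{ja}\gamma_a-s\sum_i b_{ji}\epsilon_i \qquad (1\leq j\leq c)$$
are cycles, and so is $w:=w_1\cdots w_c$. The projection
$K(g,f)\lra K(g)\otimes_PS$ is a quasi-isomorphism, and it sends $w$ to
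$v\gamma_1\cdots\gamma_c$, where $v=\det(v_{ja})$. Since this is a cycle, $v$
is killed in $S$ by all $g_a$. So $sv$ is killed in $S$ by $I$.

The annihilator of $I$ in $S$ is a $\Lambda$-torsion-free module over
$S/IS=A_{\vp^n}$. The image of $h$ in $A_{\vp^n}[1/\ell]$ is zero, because this
ring is reduced. Hence $hsv=0$ in $S$, and therefore $hsw$ is a boundary in
$K(g,f)$. All coefficients of a boundary lie in the ideal generated by the
$g_a$ and the $f_i$, which is contained in $I+\fm^N$. The coefficients in $hsw$
of the monomials in the $\epsilon_i$ are, up to sign, $hs^{c+1}$ times the
$c\times c$ minors of $(b_{ji})$. This gives \eqref{goal}.
\end{proof}

\section{Approximation by arithmetic local systems}

In this section, $X$ is a connected smooth variety and $\cF_1,\dots,\cF_m$ are
irreducible local systems on it. We put them in a deformation space with an
action of Frobenius, and apply Theorem \ref{fix}.

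Choose a model $X_0$ with a rational point $x$. The geometric Frobenius at $x$
induces an automorphism $\vp$ of $\pi:=\pi_1(X,x)$. Choose $\Lambda$ so that
$\cF_i$ is given by $\rho_i:\pi\lra\GL_{r_i}(\Lambda)$. Let $\pi'$ be the
common kernel of the reductions $\overline{\rho}_i$. After enlarging the finite
field, $\pi'$ is stable under $\vp$ and $\vp$ acts trivially on $\pi/\pi'$. Let
$\Gamma$ be the quotient of $\pi$ by the kernel of the map from $\pi'$ to its
maximal pro-$\ell$ quotient. It is topologically finitely generated, because
$H^1(\pi',\F_{\ell})$ is finite.

Let $R$ be the completed tensor product over $\Lambda$ of the universal
deformation rings of the pseudorepresentations (determinants in the sense of
\cite{C}) of $\Gamma$ attached to the $\overline{\rho}_i$. Let $H_i$ be the
$i$-th universal Cayley--Hamilton algebra over $R$. The automorphism $\vp$ acts
on $R$ and on $H_i$. We use the following facts.
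\begin{itemize}
\item $R$ is Noetherian, and it is topologically generated by the coefficients
of the characteristic polynomials of the elements of $\Gamma$
(\cite[\S 3]{C}).
\item $H_i$ is a finite $R$-module spanned by $\Gamma$, and the map
$\Gamma\lra H_i^{\times}$ is continuous (\cite[3.6]{W}).
\item For a homomorphism from $R$ to an algebraically closed field $\Omega$,
there is a unique semisimple representation of $H_i\otimes_R\Omega$ with the
given characteristic polynomials. Its kernel is the Jacobson radical
(\cite[\S 2]{C}).
\end{itemize}
They have the following consequence.

\medskip
\noindent $(*)$\quad Let $R\lra A$ be a local homomorphism to a complete
Noetherian local domain with finite residue field. Then there are a domain $A'$,
finite over $A$ and containing it, and finite $A'$-modules $M_i$ with
continuous action of $\Gamma$, whose generic fibers are the above semisimple
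representations.
\medskip

Indeed, these representations are defined over a finite extension of $\Frac A$,
and we can take for $M_i$ the $H_i\otimes_RA'$-module generated by a basis.

\begin{lem}\label{finite}
For all $n\geq 1$, $R_{\vp^n}$ is a finite $\Lambda$-module.
\end{lem}

\begin{proof}
This is de Jong's argument \cite{dJ}. If the assertion is false,
$R_{\vp^n}/\varpi$ has a quotient which is a one-dimensional domain. Its
normalization gives a $\vp^n$-invariant local homomorphism $u:R\lra\F[[t]]$
whose image is not contained in the finite field $\F$. Let $\tau$ be an
absolutely irreducible constituent of one of the representations given by
$(*)$. It is defined over a finite extension of $\F((t))$. After replacing $n$
by a multiple, we have $\tau\circ\vp^n=a\tau a^{-1}$ for some matrix $a$. After
a finite extension we may assume $\det a=1$. Since $a$ normalizes the order
spanned by $\tau(\Gamma)$ in the matrix algebra, it lies in a compact subgroup.
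So $\tau$ extends continuously to the fundamental group
$\pi\rtimes\widehat{\Z}$ of a model of $X$.

De Jong's conjecture asserts that a continuous representation of this group
over a local field of characteristic $\ell$ has finite image on $\pi$. It is
proved in \cite{G} for $\ell\neq 2$. So all the characteristic polynomials have
coefficients algebraic over $\F_{\ell}$. Hence $u(R)\subseteq\F$, a
contradiction.
\end{proof}

\begin{lem}\label{reduced}
For all $n\geq 1$, $R_{\vp^n}[1/\ell]$ is reduced.
\end{lem}

\begin{proof}
By Lemma \ref{finite}, it suffices to show that any $\vp^n$-invariant
$\Lambda$-algebra homomorphism $u:R\lra\Ql[\epsilon]/(\epsilon^2)$ has values
in $\Ql$. We may replace $n$ by a multiple. Fix $i$, let $B$ be the $\Ql$-span
of $\Gamma$ in $H_i\otimes_{R,u}\Ql[\epsilon]/(\epsilon^2)$, and write the
trace on $B$ as $T_0+\epsilon T_1$. In characteristic $0$ the trace determines
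the characteristic polynomials, so it suffices to prove $T_1=0$.

The algebra $B$ is finite-dimensional, $\vp^n$ acts on it, and $T_1$ is
invariant. Let $J$ be its radical. Then $B/J=\prod_a\End(V_a)$, where the $V_a$
are the distinct constituents of the semisimple representation with trace
$T_0$. They are permuted by $\vp^n$, hence arithmetic. So we may assume that
each $V_a$ carries a Frobenius structure of weight $0$ which induces the action
of $\vp^n$ on $\End(V_a)$. We have a Frobenius-equivariant isomorphism and
injection
\begin{gather*}
J/J^2\cong\bigoplus_{a,b}\Hom_{\Ql}(V_a,V_b)\otimes\Ext^1_B(V_a,V_b)^{\vee},\\
\Ext^1_B(V_a,V_b)\hookrightarrow H^1(X,V_a^{\vee}\otimes V_b).
\end{gather*}
As $X$ is smooth, the last group has weights $\geq 1$ by \cite[3.3.5]{D1}. So
$J/J^2$ has negative weights, and so does $J$. Hence $\vp^n-1$ is bijective on
$J$, and $T_1(J)=0$.

Thus $T_1$ is a linear combination of the traces on the $V_a$. A primitive
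idempotent of $\End(V_a)$ lifts to an idempotent of $B$. The trace of the
latter is a root of $\prod_{j=0}^{r_i}(T-j)$, hence an integer. So $T_1$
vanishes on it, and all the coefficients of the linear combination are zero.
\end{proof}

\begin{cor}\label{dense}
The periodic points are Zariski dense in every closed subset of
$\Spec R[1/\ell]$ which is stable under a power of $\vp$.
\end{cor}

\begin{proof}
A power of $\vp$ preserves each irreducible component. The conclusions of the
two lemmas pass to quotients of $R$, so we can apply Theorem \ref{fix} to the
closure of each component.
\end{proof}

Now we prove the approximation statement.

\begin{prop}\label{approx}
Fix finitely many triples $(g,f,\lam)$ as in Theorem \ref{main2}. Then there
exist irreducible arithmetic local systems $\cF'_1,\dots,\cF'_m$ of ranks
$r_1,\dots,r_m$ with the following properties.
\begin{enumerate}
\item For each triple and each $q$, the sheaves $R^qf_*g^*S_{\lam}\cF$ and
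$R^qf_*g^*S_{\lam}\cF'$ have the same generic rank.
\item The identity component of the monodromy group of $\bigoplus_i\cF'_i$ has
the same root datum as $[G^{\circ},G^{\circ}]$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that all $f$ and $g$ are defined over the finite field. Then the
generic ranks and the monodromy group do not change if we replace $(\rho_i)$ by
$(\rho_i\circ\vp)$. Let $z_0\in\Spec R[1/\ell]$ be the point given by
$(\rho_i)$. Among the Zariski closures in $\Spec R$ of the orbits of $z_0$
under the powers of $\vp$, choose a minimal one. It is irreducible, since a
power of $\vp$ preserves all its components. Write it as $\Spec A$ with $A$ a
domain, and take $A'$ and $M_i$ as in $(*)$.

We shall find a dense open subset $U$ of $\Spec A'[1/\ell]$ on which the $M_i$
are free with absolutely irreducible fibers, and on whose closed points the
following data are constant: the generic ranks in (1), and the root datum of
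the derived group of the connected monodromy group. This suffices. Indeed, the
image of $U$ contains a dense open subset of $\Spec A$. So $U$ contains a point
above the orbit of $z_0$ and, by Corollary \ref{dense}, a point above a
periodic point. The fibers at the latter point are arithmetic, and their
connected monodromy group is semisimple by \cite[1.3.9]{D1}.

First take $U$ on which the $M_i$ are free. At a point above the orbit, the
fiber of $M_i$ has the trace of an absolutely irreducible representation, so it
is absolutely irreducible. This is an open condition, so we may assume it on
all of $U$.

Next, fix a triple and let $\overline{Y}$ be the geometric generic fiber of
$f$. For a finite $A'$-module $N$ with continuous action of $\Gamma$, the
groups $H^q(\overline{Y},g^*N)$ are finite $A'$-modules, and they form a
cohomological functor of finite amplitude in $N$ (\cite{Ek}). By resolving a
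finite $A'$-module $T$ by finite free modules, we get
\begin{equation}\label{bc}
R\Gamma(\overline{Y},g^*N)\otimes^L_{A'}T=
R\Gamma(\overline{Y},g^*(N\otimes^L_{A'}T)).
\end{equation}
Take for $N$ the image of the Young symmetrizer of $\lam$ on
$\bigotimes_iM_i^{\otimes|\lam_i|}$, and shrink $U$ so that $N$ and all
$H^q(\overline{Y},g^*N)$ are free on $U$. Take for $T$ the image of $A'$ in the
residue field of a closed point of $U$. The modules $\Tor_j^{A'}(N,T)$ are
killed by a power of $\ell$ for $j>0$. So \eqref{bc} shows that the $q$-th
Betti number of the fiber is the rank of $H^q(\overline{Y},g^*N)$, which does
not depend on the point.

Finally, let $\cG$ be the Zariski closure of the image of $\Gamma$ in
$\GL(\bigoplus_iM_i)$ over $U$. Its generic fiber has a faithful semisimple
representation. After enlarging $A'$ and shrinking $U$, we may assume that
$\cG$ is smooth and $\cG^{\circ}$ is split reductive. Let $\bigoplus_j\fg_j$ be
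the decomposition of the Lie algebra of its adjoint group into simple ideals,
and let $\Gamma_1\subseteq\Gamma$ be an open pro-$\ell$ subgroup which maps
into $\cG^{\circ}(U)$. The image of $\Gamma_1$ spans $\prod_j\End(\fg_j)$ at
the generic point, so we may assume this at all points of $U$.

At a closed point, the image in $\bigoplus_j\fg_j$ of the Lie algebra of the
monodromy group is stable under $\Gamma_1$. So it is the sum of some of the
$\fg_j$. If $\fg_j$ does not occur, $\Gamma_1$ acts on $\fg_j$ absolutely
irreducibly through a finite $\ell$-group. This group is non-trivial, so it has
a non-trivial central element, which acts by a scalar different from $1$. Such
a scalar does not preserve the Lie bracket, a contradiction. Hence the
connected monodromy group lies between $\cG^{\circ}$ and its derived group at
every closed point of $U$. So $U$ has the required properties.
\end{proof}

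\section{Overconvergent $F$-isocrystals}

In this section we prove Theorem \ref{main2}. Fix an isomorphism
$\Ql\cong\overline{\Q}_p$. A lisse sheaf and an overconvergent $F$-isocrystal
on a smooth model are called compatible if their Frobenius characteristic
polynomials agree at all closed points. Compatibility is preserved by
pull-backs, duals, tensor products and Schur functors. The theorem of Abe
\cite{A} and Kedlaya \cite{Ke3} says that every irreducible lisse sheaf with
determinant of finite order on a connected smooth model is compatible with some
overconvergent $F$-isocrystal. The next lemma is a standard consequence of the
theory of weights.

\begin{lem}\label{weights}
Let $Y$ be a connected smooth variety. Let a lisse sheaf $\cF$ and an
overconvergent $F$-isocrystal $E$ on a model of $Y$ be compatible and pure of
weight $0$.
\begin{enumerate}
\item The equality $\dim H^q(Y,\cF)=\dim H^q_{\rig}(Y,E)$ holds for $q=0$ and
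for the alternating sum. It holds for all $q$ if $Y$ is proper or
$\dim Y\leq 1$.
\item If $\cF$ is irreducible on $Y$, the isocrystal underlying $E$ is
irreducible.
\end{enumerate}
\end{lem}

\begin{proof}
(1) In both theories we have Poincar\'e duality, the trace formula, and the
fact that $H^q_c$ has weights $\leq q$ (\cite{D1}; \cite{Ke1}, \cite{EL},
\cite{Ke2}). The $L$-functions of $\cF^{\vee}$ and $E^{\vee}$ agree. Their
degree gives the Euler characteristic. Put $d=\dim Y$. The group $H^{2d}_c$ is
pure of weight $2d$, being dual to $H^0$. So the factor of weight $2d$ of the
$L$-function gives $\dim H^0$. This settles the case of an affine curve. If $Y$
is proper, $H^q$ is pure of weight $q$ for all $q$, and the $L$-function gives
all the Betti numbers.

(2) We may replace $E$ by its semisimplification as an $F$-isocrystal. Then the
underlying isocrystal is semisimple (\cite[\S 3]{DA}), and its endomorphism
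algebra has dimension one by (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Take $\cF'_i$ as in Proposition \ref{approx}, descend them to a model with
determinants of finite order, and let $E_i$ be compatible with $\cF'_i$. The
underlying isocrystals are irreducible by Lemma \ref{weights}(2). For
compatible semisimple objects, the identity components of the geometric
monodromy groups have the same root datum (\cite[\S 4]{DA}). So we obtain (1).
By generic base change \cite{D2}, the dimension of $H^q(Y_z,g^*S_{\lam}\cF')$
is the generic rank of $R^qf_*g^*S_{\lam}\cF'$ for all $z$ in a dense open
subset of $Z$. Now (2) follows from Lemma \ref{weights}(1), applied to the
connected components of $Y_z$.
\end{proof}

\begin{cor}\label{groups}
Let $X$ be a connected smooth variety. For a semisimple root datum, the
following are equivalent.
\begin{enumerate}
\item It is that of the connected monodromy group of a semisimple $\ell$-adic
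local system on $X$, for one prime $\ell\neq 2,p$.
\item The same holds for every prime different from $p$.
\item It is that of the connected geometric monodromy group of a semisimple
overconvergent $F$-isocrystal on a model of $X$.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem \ref{main2} shows that (1) implies (3). In (3), we may twist the
irreducible constituents so that their determinants have finite order. Then
they are compatible with lisse sheaves for every prime different from $p$
(\cite{AE}), and (2) follows from \cite[\S 4]{DA}.
\end{proof}

\section{Limits of isocrystals}

In this section, $X$ is a connected projective smooth variety of positive
dimension, with a fixed polarization. We fix a non-principal ultrafilter on the
set of positive integers, and `for most $n$' means for all $n$ in some member
of it. We prove the following compactness theorem.

\begin{thm}\label{limit}
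For each $n\geq 1$, let $E^{(n)}=(E_1^{(n)},\dots,E_m^{(n)})$ be isocrystals on
$X$ which underlie $F$-isocrystals on a model of $X$. The model and the
coefficient field may depend on $n$, but the ranks may not. Then there exist
isocrystals $E=(E_1,\dots,E_m)$ on $X$ such that, for every $g:Y\lra X$ with
$Y$ proper smooth, every $\lam$ and every $q$, we have
$$\dim H^q_{\crys}(Y,g^*S_{\lam}E)=\dim H^q_{\crys}(Y,g^*S_{\lam}E^{(n)})
\quad\text{for most } n.$$
If there is a connected smooth closed curve $C\subseteq X$ on which all
$E_i^{(n)}$ are irreducible, we can take the $E_i$ to be irreducible.
\end{thm}

First we choose lattices. A lattice of an isocrystal is a $p$-torsion-free
$O$-crystal $\cE$ representing it. If $\varpi$ is a uniformizer of $O$, the
reduction $\cE/\varpi\cE$ is a coherent $\cO_X$-module with a nilpotent
integrable connection. The use of Langton's method for crystals in the next
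lemma is taken from \cite{ES}.

\begin{lem}\label{bounded}
Fix $r$. Every isocrystal of rank $r$ which underlies an $F$-isocrystal on a
model of $X$ has a lattice whose reduction is torsion-free and belongs to a
bounded family of sheaves depending only on $X$ and $r$.
\end{lem}

\begin{proof}
Take any lattice and replace it by its double dual on local lifts. Its
reduction is then torsion-free. Note that a torsion-free reduction of any
lattice, in any isocrystal, has degree $0$. Indeed, the lattice is locally free
along a general complete intersection curve, and on a lift of this curve it
gives a vector bundle with connection in characteristic $0$.

Suppose that the reduction $M_0$ of a lattice $\cE_0$ is torsion-free but not
slope semistable as a module with connection. Let $N_0$ be the maximal
destabilizing horizontal subsheaf, and put $Q_0=M_0/N_0$ and
$\cE_1=\mathrm{Ker}(\cE_0\lra Q_0)$. This is again a lattice, and its reduction
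$M_1$ is an extension of $N_0$ by $Q_0$. We repeat this. If the process does
not stop, Langton's argument (\cite{Lt}, \cite[2.B]{HL}) shows that the maps
$Q_j\lra Q_{j+1}$ are isomorphisms for large $j$, and that $\cE_j/\cE_{j+a}$ is
flat over $O/\varpi^a$. Then $\varprojlim_a\cE_j/\cE_{j+a}$ is a lattice whose
reduction $Q_j$ is torsion-free of negative degree, which is impossible. So we
obtain a lattice whose reduction $M$ is semistable as a module with connection.

Choose $a$ such that $T_X(a)$ is globally generated. If two consecutive slopes
of the Harder--Narasimhan filtration of the sheaf $M$ differ by more than
$\deg\cO_X(a)$, the corresponding step of the filtration is horizontal. So this
does not happen, and $\mu_{\max}(M)$ is bounded in terms of $X$ and $r$.

The class of the reduction in $K_0(X)$ does not depend on the lattice. Let
$\Phi$ be the Frobenius endomorphism of $X$ attached to a model over
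$\F_{p^b}$ on which the $F$-isocrystal is defined. Then $\Phi^*M$ is the
reduction of another lattice of the same isocrystal. So
$p^{bi}\mathrm{ch}_i(M)=\mathrm{ch}_i(M)$ for all $i$, and $M$ has the Hilbert
polynomial of $\cO_X^r$. Torsion-free sheaves with fixed Hilbert polynomial and
bounded $\mu_{\max}$ form a bounded family by \cite[4.2]{La}.
\end{proof}

Choose such lattices $\cE^{(n)}=(\cE^{(n)}_i)_i$, with coefficient ring $O_n$
and uniformizer $\varpi_n$. Their reductions need not be isomorphic, and the
ramification of $O_n$ need not be bounded. We now put most of them in one
family.

Let $A$ be a quotient of $\widetilde{B}[[t_1,\dots,t_h]]$, where
$\widetilde{B}$ is the $p$-adic completion of a smooth $W$-algebra, and put
$\fa=(p,t_1,\dots,t_h)$. By a crystal over $A$ on $X$ we mean a compatible
system of coherent crystals on $X\otimes_kA/(p,\fa^j)$ relative to $A/\fa^j$,
for $j\geq 1$. On a smooth affine formal lift $\cU$ over $W$ of an open subset
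of $X$, it is a finite module with connection over the Noetherian ring
$\cO(\cU)\widehat{\otimes}_WA$. We call it flat if these modules are flat over
$A$.

\begin{lem}\label{family}
There exist such a ring $A$, a tuple $\cE$ of flat crystals over $A$ and, for
most $n$, a $W$-algebra homomorphism $x_n:A\lra O_n$ with
$x_n(\fa)\subseteq(\varpi_n)$ and $x_n^*\cE\cong\cE^{(n)}$.
\end{lem}

\begin{proof}
We carry out Schlessinger's construction of a hull \cite{Sc} over a base. By
Lemma \ref{bounded}, the reductions of the $\cE^{(n)}$ occur as fibers, at
points $b_n$, of a flat family $M=(M_i)_i$ of modules with nilpotent integrable
connection over a $k$-scheme of finite type. (Connections on a bounded family
of sheaves are parametrized by a scheme of finite type, and the order of
nilpotence is bounded by the rank.) There is a smallest closed subset which
contains $b_n$ for most $n$. It is irreducible, and each of its dense open
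subsets contains $b_n$ for most $n$. So we may assume that the base is
$\Spec B$ with $B$ a smooth domain, and we may shrink it.

We recall the deformation theory of flat crystals. Embed $X$ in a projective
space over $W$. Crystals are then the quasi-coherent quasi-nilpotent modules
over the ring of PD differential operators with coefficients in the PD
envelope, and this ring is flat over the base. So the deformation theory of
flat modules applies (cf.\ \cite[IV.3]{I}). For a square-zero extension of the
base whose kernel $I$ is a $B$-module, there is a functorial obstruction in
$\bigoplus_i\Ext^2(M_i,M_i\otimes_BI)$, and the isomorphism classes of lifts
form a torsor under $\bigoplus_i\Ext^1(M_i,M_i\otimes_BI)$ if it vanishes. By
the Poincar\'e lemma, these groups are the de Rham hypercohomology groups of
$R\mathcal{H}om_{\cO}(M_i,M_i\otimes_BI)$ on $X_B/B$. So, after shrinking
$\Spec B$, they are of the form $T^2\otimes_BI$ and $T^1\otimes_BI$ for finite
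free $B$-modules $T^2$ and $T^1$, compatibly with base change.

Let $\widetilde{B}$ be a $p$-adic smooth lift of $B$, let $e_1,\dots,e_h$ be a
basis of $T^1$, and put $P=\widetilde{B}[[t_1,\dots,t_h]]$. We define ideals
$J_j$ and tuples of flat crystals over $P/J_j$ inductively, starting from
$J_1=\fa$ and $M$. The obstruction to lifting from $P/J_j$ to $P/\fa J_j$ lies
in $T^2\otimes_BJ_j/\fa J_j$. Let $J_{j+1}$ be generated by $\fa J_j$ and the
coordinates of this obstruction. It is the smallest ideal between $\fa J_j$ and
$J_j$ modulo which a lift exists, and we choose a lift. Note that
$J_2\subseteq(p)+\fa^2$. We choose the lift over $P/J_2$ so that it restricts
to the first order deformation of class $\sum_at_ae_a$ over $P/((p)+\fa^2)$.

We have $J_{j+1}+\fa^j=J_j$ for all $j$. Indeed, for $j\geq 2$ the left hand
side contains $\fa(J_j+\fa^{j-1})=\fa J_{j-1}$ by induction, and a lift exists
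modulo it, so the minimality of $J_j$ gives the equality. Hence
$A:=\varprojlim_jP/J_j$ is a quotient of $P$ with $A/\fa^jA=P/J_j$, and we
obtain a tuple $\cE$ of flat crystals over $A$.

Now fix $n$ with $b_n\in\Spec B$. We construct compatible homomorphisms
$u_j:P/J_j\lra O_n/\varpi_n^j$ and compatible isomorphisms
$u_j^*\cE\cong\cE^{(n)}/\varpi_n^j$, starting from $u_1=b_n$. Given $u_j$, lift
it to $u:P\lra O_n/\varpi_n^{j+1}$ by formal smoothness. Then $u$ kills
$\fa J_j$. It sends the above obstruction to the obstruction to lifting
$\cE^{(n)}/\varpi_n^j$, which is zero. So $u$ kills $J_{j+1}$. The two lifts
$\cE^{(n)}/\varpi_n^{j+1}$ and $u^*\cE$ differ by an element $\sum_a\tau_ae_a$
with $\tau_a\in(\varpi_n^j)/(\varpi_n^{j+1})$. Replace $u(t_a)$ by
$u(t_a)+\tau_a$. This does not change $u$ on $(p)+\fa^2$, which contains
$J_{j+1}$. By our choice of the lift over $P/J_2$, it changes $u^*\cE$ by
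$\sum_a\tau_ae_a$. So we obtain $u_{j+1}$, and we put
$x_n=\varprojlim_ju_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
Take $A$, $\cE$ and $x_n$ as in Lemma \ref{family}. The set
$$\fp:=\{a\in A\mid x_n(a)=0\text{ for most }n\}$$
is a prime ideal which does not contain $p$. It is finitely generated, so $x_n$
kills $\fp$ for most $n$. We replace $A$ by $A/\fp$. Then $A$ is a domain, and
each non-zero $a\in A$ satisfies $x_n(a)\neq 0$ for most $n$. By a point we
mean a continuous $W$-algebra homomorphism $x:A\lra O$, with $O$ as in
Convention (3). Each point gives a tuple of isocrystals
$E_x=(x^*\cE)[1/p]$.

On a local lift $\cU$, the modules $\cE_i[1/p]$ are locally free. Indeed, they
are flat over $A[1/p]$, every maximal ideal of
$(\cO(\cU)\widehat{\otimes}A)[1/p]$ lies over a point, and the fiber over a
point is locally free because it has a connection in characteristic $0$.

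Fix $g:Y\lra X$ and $\lam$. Let $\cN$ be the image of the Young symmetrizer on
$g^*\bigotimes_i\cE_i^{\otimes|\lam_i|}$. It is a crystal over $A$ on $Y$, and
$\cN[1/p]$ is locally free. Crystalline cohomology is a cohomological functor of
finite amplitude on the abelian category of crystals over $A$ on $Y$. Its
values are finite $A$-modules: for crystals killed by $\fa$ this is the
finiteness of de Rham cohomology of a proper morphism, and the general case
follows by $\fa$-adic completeness. So the analogue of \eqref{bc} holds. Choose
a non-zero $a_{g,\lam}\in A$ such that all $H^q_{\crys}(Y,\cN)$ become free
after inverting $pa_{g,\lam}$. As in the proof of Proposition \ref{approx}, we
obtain
\begin{equation}\label{generic}
\dim H^q_{\crys}(Y,g^*S_{\lam}E_x)=\mathrm{rank}_A\,H^q_{\crys}(Y,\cN)
\quad\text{if } x(a_{g,\lam})\neq 0.
\end{equation}
In particular, this holds for $x=x_n$ for most $n$.

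Suppose that we are given a curve $C$ as in the statement, and let $\cC$ be a
projective smooth lift of it over $W$. By Grothendieck's existence theorem,
$\cE_i|_C$ gives a coherent module with connection on $\cC\otimes_WA$. A
subconnection of a geometric fiber over $\Spec A[1/p]$ is a subbundle of degree
$0$, and these are parametrized by a Quot scheme of finite type. So the locus
of reducible fibers is constructible. It does not contain the $x_n$, which are
Zariski dense. Hence there is a non-zero $a_C\in A$ such that the members of
$E_x$ are irreducible on $C$, and therefore on $X$, whenever $x(a_C)\neq 0$.

Since $k$ is countable, there are only countably many pairs $(g,\lam)$ up to
isomorphism. So it remains to find a point $x$ at which none of countably many
given non-zero elements of $A$ vanishes. Complete $A$ at a maximal ideal and
divide by a minimal prime. We obtain a complete local domain $\widehat{A}$
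which contains $A$ and has residue field $k$. It is finite over a subring
$W[[y_1,\dots,y_d]]$, and each of the given elements divides a non-zero element
of this subring. By Baire's theorem, there is a point of $(pW)^d$ at which none
of these power series vanishes. Any point of $\widehat{A}$ above it gives the
required $x$. By \eqref{generic}, $E:=E_x$ has the stated properties.
\end{proof}

\section{Existence of crystalline companions}

Now we combine the results of the previous sections.

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\dim X\geq 1$. Let $C\subseteq X$ be a smooth curve which is a
complete intersection of ample divisors. Then $\pi_1(C)\lra\pi_1(X)$ is
surjective. Enumerate the pairs $(g:Y\lra X,\lam)$, with $Y$ connected proper
smooth, as $(g_j,\lam^{(j)})_{j\geq 1}$.

For each $n$, apply Proposition \ref{approx} to the first $n$ pairs, with
$Z=\Spec k$. We obtain irreducible arithmetic local systems $\cF^{(n)}_i$ of
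the same ranks as the $\cF_i$. Let $E^{(n)}_i$ be compatible $F$-isocrystals on
a model of $X$. By Lemma \ref{weights}(1), we have
\begin{equation}\label{eventually}
\dim H^q_{\crys}(Y_j,g_j^*S_{\lam^{(j)}}E^{(n)})=
\dim H^q(Y_j,g_j^*S_{\lam^{(j)}}\cF)
\end{equation}
for all $q$ and all $n\geq j$. The local systems $\cF_i^{(n)}|_C$ are
irreducible, so the isocrystals $E_i^{(n)}|_C$ are irreducible by Lemma
\ref{weights}(2).

Let $E$ be the tuple of irreducible isocrystals which Theorem \ref{limit}
attaches to this sequence. For each $j$ and $q$, the dimension of
$H^q_{\crys}(Y_j,g_j^*S_{\lam^{(j)}}E)$ is equal to the left hand side of
\eqref{eventually} for most $n$, hence for some $n\geq j$. So $E$ satisfies all
the equalities \eqref{betti}, and it is a crystalline companion of $\cF$.
\end{proof}

\end{document}
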